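\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cX}{\mathcal X}
\newcommand{\cC}{\mathcal C}
\newcommand{\FF}{\mathbb F}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Div}{div}

\begin{document}
\title{Rigid semiregular curves on surfaces of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
A semiregular immersion of a smooth curve $C$ into a surface $X$ has genus at least $K_X.C+1-p_g(X)$. We prove that this bound is attained on every complex surface of general type, in every sufficiently divisible multiple $nL$ of an ample class. The curves attaining it are infinitesimally rigid, and their number grows at least like $n^{cn}$. All larger genera up to the arithmetic genus occur as well. The curves are lifts of reducible maps in characteristic $p$, some of whose components factor through Frobenius.
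\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the existence of curves of small geometric genus on a smooth complex projective surface $X$ of general type. We write $K$, $p_g$ and $q$ for its canonical class, geometric genus and irregularity. The surface need not be minimal, nor general in its moduli space.

The problem goes back to Severi, who showed that irreducible plane curves of given degree exist in every possible genus and move in families of the expected dimension. On other surfaces, the condition which guarantees the expected behavior is \emph{semiregularity} \cite{KS,B}. Nishinou \cite{N} extended it from subvarieties to maps. An immersion $\varphi\colon C\to X$ from a reduced complete curve is called semiregular if $H^0(X,K)\to H^0(C,\varphi^*K)$ is surjective, and he proved that such a map is unobstructed.

Let us call an integral curve in $X$ \emph{regular} if its normalization $\varphi\colon C\to X$ is a semiregular immersion. The normal bundle is $N_\varphi=\omega_C\otimes\varphi^*K^{-1}$. Semiregularity gives $h^1(N_\varphi)\le p_g$, so the genus $g$ of $C$ satisfies
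\begin{equation}\label{eq:bound}
0\le h^0(N_\varphi)\le g-1-K.C+p_g .
\end{equation}
We call the curve \emph{rigid} if $H^0(N_\varphi)=0$. The existence problem asks which of the genera allowed by \eqref{eq:bound} occur.

All of them occur, with nodal curves, on general K3 surfaces \cite{C}, and in large degree on general surfaces of degree at least four in $\mathbb P^3$ \cite{CC}. These proofs degenerate the surface. On a given surface of general type, the regularity criteria of \cite{CS} apply to curves in $|nL|$ whose genus has order $n^2$; see also \cite{DS}. When $K$ is effective, Nishinou \cite[Theorem 4]{N} constructed nodal curves in the class $nL$ with genus at most $An$. For sufficiently ample $L$ his constant is $A=K.L+p_a(L)$, whereas \eqref{eq:bound} allows $K.L$. We obtain the exact range.

\begin{thm}\label{thm:1}
Let $X$ be a smooth complex projective surface of general type and $L$ an ample class. There is an integer $n_0>0$ such that for every positive multiple $n$ of $n_0$, the numerical class $nL$ contains a regular curve of geometric genus $g$ if and only if
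\[
nK.L+1-p_g\le g\le p_a(nL).
\]
\end{thm}

The essential case is the lowest genus, where the curves are rigid. They are the counterparts of rational curves on a K3 surface, for which the same formula gives $g=0$. Every projective K3 surface over $\mathbb C$ contains infinitely many rational curves \cite{CGL}. We know of no earlier construction of rigid curves that applies to every surface of general type.

\begin{thm}\label{thm:2}
One can choose $n_0$ and a constant $c>0$ so that for every positive multiple $n$ of $n_0$, the numerical class $nL$ contains at least $n^{cn}$ rigid regular curves of geometric genus $nK.L+1-p_g$. In particular, rigid curves are Zariski dense in $X$.
\end{thm}

By comparison, the Yau--Zaslow numbers of $nL$ on a K3 surface grow only exponentially in $n$. In terms of $\delta=p_a-g$, Theorem \ref{thm:1} and Riemann--Roch give the following.

\begin{cor}
For $n$ sufficiently divisible and every $\delta$ with $0\le\delta\le\dim|nL|+q$, the numerical class $nL$ contains an integral curve with $\delta$-invariant $\delta$ whose normalization map has a smooth deformation space of dimension $\dim|nL|+q-\delta$.
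\end{cor}

A rigid curve cannot be obtained by smoothing a reducible curve on $X$, since the smoothing parameter would move it. We use a prime number $p$ as the parameter. Modulo $p$ we glue curves of two kinds. Those of the first kind are mapped by Frobenius. They lift modulo $p^2$ only with poles, and this forces the nodes placed at the poles to be smoothed. Those of the second kind are embedded, and each passes through exactly enough poles to be held fixed. The two kinds are matched by counting over a finite field. The obstruction on the first kind is then removed by Newton iteration, and on the second by semiregularity.

Several of these ideas have precedents. Composing a curve with Frobenius is Mori's device \cite{Mo}. Lifting reducible curves from characteristic $p$ is the method of \cite{BHT,LL,CGL} for K3 surfaces. Dividing the differential of a lifted inseparable map by $p$ is familiar from \cite{DI} and from the study of covers of curves; see \cite{Ma,SWZ}. The assembly of blocks, and the resulting factorial count, resemble those of Kahn and Markovic \cite{KM}.

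Two questions remain open here. All branches of our curves are smooth, but we do not prove that the singularities are ordinary nodes. We also do not treat large $n$ which are not multiples of $n_0$.

\section{Positivity and reduction modulo $p$}\label{sec:model}
The assumption on $X$ is used only through the following standard fact.

\begin{lem}\label{lem:positive}
For a suitable large integer $a$ divisible by $4$ and a general $C\in|aL|$, every quotient line bundle of $\Omega^1_X|_C$ has positive degree.
\end{lem}
\begin{proof}
Let $G$ be a torsion free quotient of $\Omega_X^1$ of rank one. Since $X$ is not uniruled, $c_1(G).H\ge0$ for all ample $H$ by Miyaoka's theorem \cite{Mi}. If $c_1(G).L=0$, then $c_1(G)$ is numerically trivial, because the ample cone is open. The kernel of $\Omega^1_X\to G$ is then a big invertible subsheaf, contrary to Bogomolov's theorem \cite{Bo}. Thus $c_1(G).L>0$.

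If $\Omega_X^1$ is not $L$-semistable, its restriction to a general $C$ is therefore an extension of line bundles of positive degree. If it is semistable, the restriction is semistable of positive degree by \cite{MR}.
\end{proof}

Fix a very ample $B=bL$ such that
\[
H^1(B)=H^2(B)=0,\qquad B^2>p_g(K.B+1)+6,
\]
and such that $r:=(B^2-K.B)/2+p_g$ is at least $3$. For a smooth $D\in|B|$ with normal bundle $N_D$, we then have
\begin{equation}\label{eq:D}
H^0(K)\cong H^0(K|_D),\qquad H^1(N_D)\cong H^2(\cO_X),\qquad h^0(N_D)=r.
\end{equation}
Let $\pi\colon X\to\mathbb P^2$ be given by a general net in $|B|$. By \cite[Theorem 1.1]{CF}, the ramification in a fiber of $\pi$ consists of at most two simple points or one double point. Hence each fiber contains at least $B^2-4$ points where $\pi$ is \'etale. For a line $\ell$ put $D_\ell=\pi^{-1}(\ell)$.

Next fix a very ample $A=aL$ as in Lemma \ref{lem:positive}, with $a>b$. Put $\kappa=K.A\ge4$ and $\gamma=p_a(A)$. Both $\kappa$ and $\gamma-1$ are even.

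Spread these data out over a finitely generated subring of $\mathbb C$. After localizing, the Hodge numbers are constant, the above properties hold in all geometric fibers, and the general $D_\ell$ is smooth in each fiber. We can also assume that the Picard scheme is smooth along its zero section. By Cassels' theorem \cite{Ca}, the ring embeds in $\mathbb Z_p$ for infinitely many $p$. Fix such a prime $p>9\gamma$, so large that the integer
\begin{equation}\label{eq:k}
k=\frac{p\kappa-\gamma+1}{2}
\end{equation}
satisfies $k\ge4A.B$.

Let $\FF=\overline{\FF}_p$, $W=W(\FF)$ and $W_n=W/p^n$. Let $\cX$ be the resulting model over $W$ and $X_0$ its special fiber, with tangent bundle $T$. By \emph{coordinates} we mean local \'etale coordinates $x_1,x_2$ defined over $\mathbb Z_p$. Let $F\colon X_0\to X_0$ be the $\FF$-linear Frobenius, so that $F^*x_i=x_i^p$.

Let $U\subset|A|$ be the set of smooth curves $C\subset X_0$ such that all line subbundles of $\Omega^1_{X_0}|_C$ have degree at most $\kappa-1$. It is open, nonempty and defined over $\FF_p$. For $C\in U$, the curve $F(C)$ also belongs to $U$, and $C\to F(C)$ is the relative Frobenius.

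\section{Lifts of Frobenius along curves}
\subsection{The bundle of lifts}
A local lift $F_u$ of $F$ over $W_2$ has the form $x_i\mapsto x_i^p+pu_i$. These lifts form a torsor under $F^*T$, see \cite{DI}. Equivalently, they are the sections $u$ lying over $1$ in an extension
\[
0\to F^*T\to\cE\to\cO_{X_0}\to0 .
\]
Put
\begin{equation}\label{eq:nabla}
\nabla u=\frac{dF_u}{p}=\sum_i(x_i^{p-1}dx_i+du_i)\otimes F^*\partial_i .
\end{equation}
Together with the canonical connection on $F^*T$, this defines a connection on $\cE$, as in \cite{OV}. We use it to bound the instability of $\cE$, following an argument familiar from \cite{SB}.

\begin{lem}\label{lem:vanish}
Let $C\in U$. Then $H^1(C,\cE\otimes M)=0$ for every line bundle $M$ on $C$ of degree at least $k-3$.
\end{lem}
\begin{proof}
Let $G_1\subset\cE^\vee|_C$ be a line subbundle of degree $d$. Let $G_{i+1}$ be the saturation of $G_i+\nabla G_i$, and let $G$ be the horizontal subbundle at which this sequence stops. Until it stops, $\nabla$ induces nonzero maps of line bundles $G_i/G_{i-1}\to(G_{i+1}/G_i)\otimes\omega_C$. Since $G$ has rank at most three, its slope is at least $d-2(\gamma-1)$.

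Suppose $G$ contains $\cO_C\subset\cE^\vee|_C$. By Cartier descent, $G/\cO_C$ is the pull back of a subbundle of $\Omega^1_{X_0}|_{F(C)}$. According to its rank, the slope of $G$ is $0$, at most $p(\kappa-1)/2$, or $p\kappa/3$.

Otherwise $G$ embeds horizontally in $F^*\Omega^1_{X_0}|_C$. Its image is generically spanned by horizontal sections $\alpha=\sum\beta_i^pF^*dx_i$ with $\beta_i\in\FF(C)$. The preimage $\tilde\alpha$ of $\alpha$ in $G$ is horizontal. For the lift $u$ with $u_1=u_2=0$ we get
\[
d\langle\tilde\alpha,u\rangle=\sum\beta_i^px_i^{p-1}dx_i .
\]
Applying the Cartier operator gives $\sum\beta_idx_i=0$ on $C$. So $G$ embeds in the $p$-th power of the conormal bundle of $C$, and has negative degree.

In all cases $d\le p(\kappa-1)/2+2(\gamma-1)$. If $H^1(\cE\otimes M)\ne0$, Serre duality gives a nonzero map $M\otimes\omega_C^{-1}\to\cE^\vee|_C$. Then $k-3\le p(\kappa-1)/2+4(\gamma-1)$, which contradicts $p>9\gamma$.
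\end{proof}

\subsection{Blocks}
Let $u$ be a rational section of $\cE|_C$ lying over $1$, and put $\psi=\nabla u$. Consider a simple pole of $u$, with local parameter $z$, and let $x$ be its image under $F$. In coordinates,
\[
(u_1,u_2)=\frac vz+\cdots,\qquad \psi=\Big(-\frac v{z^2}+\psi_0+\cdots\Big)dz,\qquad v,\psi_0\in T_x .
\]
The direction of $v$ and the bivector $\theta=\psi_0\wedge v\in\wedge^2T_x$ are independent of all choices. Indeed, $\psi$ is regular modulo $v$, and a change of coordinates acts on the frame of $F^*T$ by a matrix which is constant modulo $z^p$. We call $x$ the \emph{position} of the pole. Its \emph{flux} is the functional
\[
\Phi\in H^0(X_0,K)^\vee,\qquad \Phi(\eta)=\eta(\theta).
\]
If $\pi$ is \'etale at $x$, there is a unique line $\ell$ such that $D_\ell$ passes through $x$ with tangent direction $v$. We say that the pole \emph{belongs to} $\ell$.

\begin{defn}\label{def:block}
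A \emph{block} is a pair $(C,u)$ as above, with $C\in U$, satisfying the following conditions.
\begin{enumerate}
\item The polar divisor $Z$ of $u$ consists of $k$ distinct points, on which $\pi\circ F$ is injective.
\item The section $\psi$ of $F^*T\otimes\omega_C(2Z)$ vanishes nowhere.
\item The line bundle $N_u=\omega_C(2Z)\otimes F^*K^{-1}$ has no cohomology.
\item At each pole, $\theta\ne0$, the map $\pi$ is \'etale at $x$, and $D_\ell$ is smooth.
\end{enumerate}
\end{defn}

The number $k$ was chosen to make $\deg N_u=\gamma-1$. Condition (2) gives an exact sequence
\begin{equation}\label{eq:Nu}
0\to T_C(-2Z)\xrightarrow{\ \psi\ }F^*T|_C\to N_u\to0 .
\end{equation}
Let $\Lambda$ be the four dimensional variety of triples $(x,[v],\theta)$.

\begin{prop}\label{prop:blocks}
There is a family of blocks with numbered poles over an irreducible variety $\mathcal Z$, such that each pole defines a dominant map $\mathcal Z\to\Lambda$.
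\end{prop}
\begin{proof}
Let $S$ parametrize triples $(C,E,\sigma)$ with $C\in U$, $E\in C^k$ and $\sigma\in H^0(C,\cE(E))$. By Lemma \ref{lem:vanish}, it is a vector bundle over an irreducible variety, and $\sigma$ can be prescribed on any divisor of degree three. Let $\sigma_0$ be the image of $\sigma$ in $H^0(\cO_C(E))$, and put $u=\sigma/\sigma_0$.

Fix $C$ and $E$. Each of the following imposes at least two conditions on $\sigma$:
\begin{itemize}
\item $\sigma$ vanishes at a given point;
\item $\sigma_0$ has a multiple zero at a given point;
\item $\sigma_0$ vanishes at two given points of a fiber of $\pi\circ F$;
\item $\sigma_0\neq0$ and $\nabla u=0$ at a given point.
\end{itemize}
The points or pairs involved vary in dimension at most one. So a general $\sigma$ satisfies (1) and (2). We have $Z\sim E$ and $k\ge\gamma$, and doubling is surjective on the Jacobian. Hence for general $E$, the bundle $N_u$ is general of degree $\gamma-1$, which gives (3).

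Let $S'$ parametrize points of $S$ together with a zero of $\sigma_0$. It is also a vector bundle over an irreducible variety. Over the open set where (1)--(3) hold, $S'\to S$ is finite and \'etale. The map from this part of $S'$ to $\Lambda$ is dominant, because the zero can be a general point of $X_0$, and the $2$-jet of $\sigma$ there is subject only to the vanishing of $\sigma_0$. After shrinking $S$, condition (4) therefore holds at every pole. Take for $\mathcal Z$ a connected component of the \'etale cover of $S$ which numbers the poles. Each pole maps it onto $S'$.
\end{proof}

\section{Construction of maps in characteristic $p$}
\subsection{A finite supply of blocks}
We need blocks whose poles belong to comparatively few lines. Put $M=2rB^2+2+kp^3$.

\begin{lem}\label{lem:core}
There is a nonempty finite set $\mathfrak B$ of blocks with the following properties. Let $\Sigma_\ell$ be the set of their poles which belong to $\ell$.
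\begin{enumerate}
\item Each $\Sigma_\ell$ is empty or has at least $M$ elements.
\item The positions of the poles in $\Sigma_\ell$ have distinct images under $\pi$.
\item If $p_g>0$, at most $k$ poles in $\Sigma_\ell$ have any given flux.
\end{enumerate}
\end{lem}
\begin{proof}
Attach to a pole the label $(\ell,\pi(x))$ and, if $p_g>0$, a second label $(\ell,\Phi)$. By Proposition \ref{prop:blocks}, each label of each pole defines a map on $\mathcal Z$ whose image has dimension at least three. Let $d=\dim\mathcal Z$. After shrinking $\mathcal Z$, all fibers of these maps have dimension at most $d-3$.

Let $\FF_Q$ be a large field of definition. By the Lang--Weil estimates, $\mathcal Z$ has at least $Q^d/2$ rational points, and each fiber has $O(Q^{d-3})$, uniformly. Choosing points one at a time, we find at least $\epsilon Q^3$ blocks, no two of which share a label. Here $\epsilon>0$ is independent of $Q$. This gives (2) and (3).

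As long as some line has between $1$ and $M-1$ poles, delete all blocks with a pole belonging to it. Each line is treated at most once, and all these lines are defined over $\FF_Q$. So at most $M(Q^2+Q+1)$ blocks are deleted, and some remain when $Q$ is large.
\end{proof}

Fix $\mathfrak B$ and put $t=|\mathfrak B|$. The poles of one block which belong to $\ell$ have their positions in $F(C)\cap D_\ell$. Therefore
\begin{equation}\label{eq:quarter}
|\Sigma_\ell|\le tA.B\le tk/4 .
\end{equation}
A \emph{piece} is a subset $P\subset\Sigma_\ell$ of $r$ poles such that $H^0(N_{D_\ell}(-P))=0$, where poles are identified with their positions. Its flux $\Phi(P)$ is the sum of the fluxes of its poles.

\begin{lem}\label{lem:partition}
Let $\Sigma\subset\Sigma_\ell$ have more than $rB^2$ elements, and let $R$ be a positive multiple of $r$. Then $R$ copies of $\Sigma$ can be partitioned into pieces, one of which may be prescribed.
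\end{lem}
\begin{proof}
Each pole gives a nonzero vector of $H^0(N_{D_\ell})^\vee$, up to scale. The pieces are the bases, and a proper subspace contains at most $B^2$ poles. By Edmonds' theorem \cite{E}, a finite family of vectors splits into $N$ independent families if every subfamily of rank $j$ has at most $Nj$ members. Remove the prescribed piece, and apply this with $N=R|\Sigma|/r-1\ge RB^2$.
\end{proof}

\subsection{Admissible maps}
Take finitely many copies of blocks in $\mathfrak B$, and a partition of all their poles into pieces $P_1,\dots,P_N$. For $P_j\subset\Sigma_\ell$, take a copy $D_j$ of $D_\ell$. Glue each pole in $P_j$ to its position on $D_j$.

If $p_g>0$, also glue $D_j$ to $D_{j+1}$, for each $j<N$, along a set $Y_j$ of $p_g$ points where their images cross transversally. We call these nodes \emph{links}. All gluing points on a component are required to be distinct.

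This gives a nodal curve $\Gamma$ and a finite map $\varphi_1\colon\Gamma\to X_0$. It is $F|_C$ on each block and the inclusion on each $D_j$.

\begin{defn}
The map $\varphi_1$ is \emph{admissible} if $\Gamma$ is connected and the following holds.
\begin{itemize}
\item If $p_g>0$, then for each $j<N$ the evaluations at $Y_j$ form a basis of $H^0(X_0,K)^\vee$, in which
$\Psi_j=\Phi(P_1)+\dots+\Phi(P_j)$
has no zero coordinate.
\item If $p_g=0$, some piece occurs exactly once among the $P_j$.
\end{itemize}
\end{defn}

The first condition will force the links to be smoothed. The second will exclude multiple covers.

\begin{prop}\label{prop:admissible}
There are an integer $n_1>0$ and a constant $c_1>0$ such that, for every $m\ge1$, there are at least $c_1(m-1)!$ nonisomorphic admissible maps with $\varphi_{1*}\Gamma\sim mn_1L$.
\end{prop}
\begin{proof}
A block contributes $paL$ to the class, and a piece contributes $bL$.

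\emph{The case $p_g>0$.} By \eqref{eq:quarter}, at least four lines carry poles. On four distinct lines choose pieces $P^1,\dots,P^4$ whose fluxes are linearly independent over $\FF_p$. This is possible because the last pole of each piece has to avoid at most $B^2+kp^3$ poles.

Partition the poles of $2rm$ copies of $\mathfrak B$ into pieces, including these four. There are $2mtk\geq 8$ pieces, and at most a quarter of them belong to any one line. So the remaining pieces can be arranged in pairs $(P,P')$ whose members belong to different lines. Now take $p$ copies of everything, so that each block occurs $R=2prm$ times.

To order the pieces, start with the word $(P^1P^2P^3P^4)^p$. Its proper nonempty initial segments have nonzero flux. For each pair $(P,P')$, choose $i\in\{1,2,3\}$ with
\[
\Phi(P^1)+\dots+\Phi(P^i)\notin\FF_p\Phi(P)+\FF_p\Phi(P').
\]
Insert $(PP')^p$ or $(P'P)^p$ directly after the first occurrence of $P^i$ in the starting word. One of the two choices keeps adjacent pieces on different lines. The inserted word has total flux zero. Hence in the end $\Psi_j\ne0$ for all $j<N$.

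We choose the links in order. The images of $D_j$ and $D_{j+1}$ meet in a fiber of $\pi$, transversally in at least $B^2-4$ points. By Lemma \ref{lem:core}(2), at most two of these points are positions of poles in $P_j\cup P_{j+1}$, and at most $p_g$ lie in $Y_{j-1}$. More than $p_gK.B$ points remain. A nonzero $\eta\in H^0(K)$ vanishes at no more than $K.B$ of them. So we can choose $p_g-1$ points whose evaluations, together with $\Psi_j$, form a basis. We can then choose one more point whose evaluation has no zero coordinate in this basis. These points form the required set $Y_j$.

The resulting map is admissible, with $n_1=2pt(rpa+kb)$. Keep the chain of pieces fixed. Each pole of $\mathfrak B$ occurs in $R$ pieces, and these can be matched arbitrarily with the $R$ copies of its block. Allowing for renumbering of the copies and reversal of the chain, we get at least $(R!)^{t(k-1)}/2$ isomorphism classes.

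\emph{The case $p_g=0$.} Split one nonempty $\Sigma_\ell$ into sets $\Sigma^1,\Sigma^2$ with more than $rB^2$ elements each. Partition the poles of $r$ copies of $\mathfrak B$ into pieces, treating $\Sigma^1$ and $\Sigma^2$ separately. For $i=1,2$, let $G_i$ be a copy of a connected component of the dual graph which contains a piece $P^i\subset\Sigma^i$. All vertices have valence at least three. Every finite cover of $G_i$ again describes a gluing of blocks and pieces.

Replacing $G_i$ by its homology cover modulo $2$, we may assume it has no separating edge. Indeed, a separating edge has cycles on both sides, and their commutator lifts to a closed path which crosses four distinct lifts of the edge once each. Further finite covers also have no separating edge.

Take connected covers $G_i'\to G_i$ of degree $m$, and a vertex over $P^i$ in each. By the exchange property of bases, there are $e_i\in P^i$ whose interchange turns $P^1$ and $P^2$ into two new pieces. Make this interchange at the chosen vertices. The resulting graph is connected. Each new piece meets both $\Sigma^1$ and $\Sigma^2$, and occurs exactly once since $r\geq3$. So the map is admissible, and its class is $m$ times a fixed multiple of $L$.

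The group $\pi_1(G_1)$ is free of rank at least two, so there are at least $(m-1)!$ choices of $G_1'$. We recover the corresponding curve and its map to $X_0$ by undoing the interchange. The nodes on one component have distinct images in $X_0$. So the covering $G_1'\to G_1$ is then determined by the image of a single vertex. Thus at most $|G_1|$ covers give the same admissible map.
\end{proof}

\section{Calculation of the obstruction to lifting}
Fix an admissible map $\varphi_1\colon\Gamma\to X_0$. A \emph{lift} over $W_n$ means a flat lift of the source together with a lift of the map to $\cX$. Let $\Gamma_F$ be the union of the blocks and $\Gamma_D$ the union of the $D_j$. From now on $Z=\Gamma_F\cap\Gamma_D$. The restriction of $\varphi_1$ to $\Gamma_D$ is an immersion, with normal bundle $\nu=\omega_{\Gamma_D}\otimes\varphi_1^*K^{-1}$.

\begin{lem}\label{lem:network}
We have $H^0(\nu(-Z))=0$ and $H^1(\nu(-Z))^\vee=H^0(X_0,K)$.
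\end{lem}
\begin{proof}
The bundle $N_{D_j}(-P_j)$ has no sections and has Euler characteristic $-p_g$. By duality and \eqref{eq:D}, $H^0(K|_{D_j}(P_j))=H^0(X_0,K)$. A section of $\varphi_1^*K(Z)$ on $\Gamma_D$ is therefore a sequence of global forms $\eta_j$ agreeing at the links. They are all equal, by the choice of $Y_j$. This computes $H^1$. Finally $\chi(\nu(-Z))=-Np_g+(N-1)p_g=-p_g$.
\end{proof}

\subsection{A residue formula}
The next lemma is the classical semiregularity argument \cite{KS,Mu}, applied to one component of a finite map.

\begin{lem}\label{lem:residue}
Let $h\colon\Gamma'\to X_0$ be a finite map from a projective nodal curve, with $h_*\Gamma'$ linearly equivalent to a multiple of $L$. Let $D\subset\Gamma'$ be a component mapped isomorphically onto a smooth member of $|B|$. Let $Y\subset D$ be a finite set such that no node of $\Gamma'$ maps to $h(Y)$.

Let $h_n$ be a lift of $h$ over $W_n$, and $h'$ a lift of $h_n|_{\Gamma'\setminus Y}$ over $W_{n+1}$. For $y\in Y$, let $\xi_y$ be the rational section of $N_D$ by which $h'$ differs from a lift of $h_n$ defined near $y$. Then
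\[
\sum_{y\in Y}\res_y(\eta\,\xi_y)=0\qquad\text{for all }\eta\in H^0(X_0,K).
\]
\end{lem}
\begin{proof}
The direct image of the structure sheaf under $h_n$ has a locally free resolution of length one. Its determinant defines a relative Cartier divisor $\Div h_n$, see \cite{KnM}. This construction is local on the target, commutes with base change, and is additive for disjoint unions. For a closed immersion it gives the image.

Let $\mathcal K$ be the sheaf of rational functions on $X_0$. The local lifts of $\Div h_n$ to Cartier divisors over $W_{n+1}$, not necessarily effective, form a torsor under $\mathcal K/\cO$. The line bundle $\cO(\Div h_n)$ lifts, since $L$ lifts and the Picard scheme is smooth along its zero section. Its canonical section lifts as a rational section. So the torsor is trivial.

We compute its class. Over $X_0\setminus h(Y)$ use $\Div h'$. Over a small neighborhood of $h(y)$, the curve $D$ is open and closed in the source. There use the local lift on $D$ and $h'$ on the other components. The resulting cocycle is $(\xi_y)$, with values in $N_D=\cO(D)/\cO\subset\mathcal K/\cO$. The map
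\[
H^1(N_D)\to H^1(\mathcal K/\cO)=H^2(\cO)
\]
is the isomorphism in \eqref{eq:D}. Hence $(\xi_y)$ is zero in $H^1(N_D)$, and Serre duality gives the formula.
\end{proof}

As a consequence, only the blocks can obstruct a lift.

\begin{lem}\label{lem:extend}
Let $\varphi_n$ be a lift of $\varphi_1$ over $W_n$. Suppose it has a lift $\varphi'$ over $W_{n+1}$ on an open neighborhood of $\Gamma_F$. Then it has a lift on all of $\Gamma$ which equals $\varphi'$ on $\Gamma_F\setminus Z$ and has the same source as $\varphi'$ near $Z$.
\end{lem}
\begin{proof}
On $\Gamma_D\setminus Z$ the map is an immersion. So local lifts of $\varphi_n$ have no automorphisms and form a torsor under $\nu$. Consider those lifts whose difference from $\varphi'$ vanishes at $Z$. They form a torsor under $\nu(-Z)$ on $\Gamma_D$. Near $Z$, each of them is obtained by changing $\varphi'$ by a section of $\varphi_1^*T$ which is zero on $\Gamma_F$. It therefore suffices to find a global section of this torsor.

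Let $Y$ consist of $p_g$ general points of $D_1$. By Lemma \ref{lem:network}, $H^1(\nu(Y-Z))=0$. We thus obtain a lift on $\Gamma\setminus Y$ for which each $\xi_y$ has at most a simple pole. The evaluations at $Y$ are independent on $H^0(K)$, so these poles vanish by Lemma \ref{lem:residue}. Hence the lift extends across $Y$.
\end{proof}

\subsection{Lifting to all orders}
At a node, a lift has completed local ring $W_n[[z,w]]/(zw-\tau)$ with $\tau\in pW_n$. In coordinates, the map has the form
\begin{equation}\label{eq:node}
\alpha(z)+\beta(w),\qquad \beta(0)=0,
\end{equation}
where $\alpha$ and $\beta$ are pairs of power series. At a point of $Z$, we let $z$ be the parameter on the block. Then $\alpha$ is a series in $z^p$ modulo $p$.

\begin{prop}\label{prop:lift}
There is a lift $\varphi\colon\cC\to\cX$ of $\varphi_1$, with $\cC$ projective over $W$, such that
\begin{equation}\label{eq:star}
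\tau\in pW^\times\ \text{ at each point of }Z,\qquad
d\varphi\equiv p\psi\bmod p^2\ \text{ on }\Gamma_F\setminus Z .
\end{equation}
\end{prop}
\begin{proof}
Put $V=\Gamma_F\setminus Z$. It is an affine open subset of $\Gamma$.

We first lift over $W_2$. At a point of $Z$, the curve $D_j$ is tangent to the polar part $v/z$ of $u$. So $v=\lambda\, d\varphi_1(\partial_w)$ with $\lambda\in\FF^\times$. Choose a lift of $\Gamma$ with $\tau=p\lambda$ at each of these nodes.

On $V$, the section $u$ defines a lift of the map, namely the composite of $F_u$ with any local lift of the inclusion $C\subset X_0$. It is given by $\tilde x_i^{\,p}+pu_i$, where $\tilde x_i$ is any lift of $x_i|_C$. Now take any lift on an affine neighborhood of a point of $Z$. Substituting $w=p\lambda/z$ in \eqref{eq:node}, we see that on $V$ it has the form
\[
\tilde x_i^{\,p}+p\,(v_i/z+\text{regular terms}).
\]
The two lifts therefore differ by a section of $F^*T|_C$ which is regular at the node. Extend this section to the affine neighborhood, and use it to correct the second lift. We obtain a lift on a neighborhood of $\Gamma_F$. Lemma \ref{lem:extend} gives a global lift $\varphi_2$, which satisfies \eqref{eq:star} by \eqref{eq:nabla}.

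Now let $n\ge2$ and let $\varphi_n$ satisfy \eqref{eq:star}. We construct a lift $\varphi_{n+1}$ which satisfies \eqref{eq:star} and agrees with $\varphi_n$ modulo $p^{n-1}$. Let $V'\subset\Gamma$ be an affine neighborhood of $Z$. Lift the source over $W_{n+1}$, and lift the map separately on $V$ and $V'$. On $V\cap V'$ the two lifts differ by $p^ne$, with $e$ a section of $F^*T$. Since $H^1(N_u)=0$ for every block, \eqref{eq:Nu} gives
\[
e=e_1-e_2+\psi(\vartheta).
\]
Here $e_1$ and $e_2$ are sections on $V$ and $V'\cap\Gamma_F$, and $\vartheta$ is a vector field on $V\cap V'$. Extend $e_2$ to $V'$ and correct the two lifts. The difference becomes $p^n\psi(\vartheta)$.

Lift $\vartheta$, and consider the automorphism $\exp(p^{n-1}\vartheta)$ of the overlap. If $f$ is a coordinate of the map, then $\vartheta f$ is divisible by $p$. For $j\ge2$ we have $j(n-1)+1-v_p(j!)\ge n+1$, since $n\geq 2$ and $p\ge5$. Hence
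\[
\exp(p^{n-1}\vartheta)f\equiv f+p^{n-1}\vartheta f\pmod{p^{n+1}} .
\]
By \eqref{eq:star}, this automorphism changes the map by exactly $p^n\psi(\vartheta)$. Regluing $V$ to the rest of the curve by it, or by its inverse, removes the difference.

Modulo $p^n$, the regluing gives a new lift of $\varphi_1$. It agrees with $\varphi_n$ modulo $p^{n-1}$, satisfies \eqref{eq:star}, and lifts over $W_{n+1}$ on $V\cup V'$. Lemma \ref{lem:extend} now gives $\varphi_{n+1}$.

The maps $\varphi_{n+1}\bmod p^n$ form a compatible system. Since $\varphi_1^*L$ is ample, Grothendieck's existence theorem makes it algebraic.
\end{proof}

\subsection{Smoothing of the links}
For $m\geq1$, let $\Delta_j^{(m)}$ be the restriction of $\varphi\bmod p^m$ to the complement in $D_j$ of the nodes of $\Gamma$. It lifts the inclusion of this open curve in $X_0$.

\begin{lem}\label{lem:links}
At every link, $\tau\in p^2W^\times$. Moreover, $\Delta_j^{(2)}$ extends to a lift of $D_j$, whereas $\Delta_j^{(3)}$ extends across no point of $P_j$.
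\end{lem}
\begin{proof}
At a node on $D_j$, let $w$ be the parameter on $D_j$. Then $\Delta_j^{(m)}$ is parametrized by
\begin{equation}\label{eq:branch}
\alpha(0)+\beta(w)+\alpha'(0)\,\tau/w+\cdots .
\end{equation}
At a point of $P_j$, condition \eqref{eq:star} gives $\alpha'(0)\equiv p\psi_0$ and $\tau\beta'(0)\equiv pv$ modulo $p^2$. The coefficient of $z^2$ in $\alpha$ is divisible by $p$. So modulo $p^3$, the polar part of \eqref{eq:branch} is $p^2c/w$, where
\begin{equation}\label{eq:flux}
c\wedge\beta'(0)=\psi_0\wedge v=\theta .
\end{equation}
At a link with $\tau\in p^mW$, the polar part modulo $p^{m+1}$ is $\alpha'(0)\tau/w$.

For $y\in Y_j$ let $\tau_y$ be its parameter, and put $e_y(\eta)=\eta(\alpha'(0)\wedge\beta'(0))$, with $\beta$ the branch on $D_j$. By transversality, $e_y$ is a nonzero multiple of evaluation at $y$. Seen from $D_{j+1}$, the same expression has the opposite sign. If all $\tau_y$ lie in $p^mW$, put
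\[
S_j^{(m)}=\sum_{y\in Y_j}(\tau_y/p^m\bmod p)\,e_y,\qquad S_0^{(m)}=S_N^{(m)}=0 .
\]

Apply Lemma \ref{lem:residue} with $\Gamma'=D_j$, $n=1$ and $h'=\Delta_j^{(2)}$. The points of $P_j$ contribute nothing, so $S_j^{(1)}=S_{j-1}^{(1)}$. Thus all $S_j^{(1)}$ vanish. Since the $e_y$ with $y\in Y_j$ are independent, every $\tau_y$ lies in $p^2W$. So $\Delta_j^{(2)}$ has no polar parts and extends to a lift of $D_j$.

Now apply the lemma to this lift, with $n=2$ and $h'=\Delta_j^{(3)}$. By \eqref{eq:flux},
\[
S_j^{(2)}-S_{j-1}^{(2)}+\Phi(P_j)=0 .
\]
Hence $S_j^{(2)}=-\Psi_j$, and admissibility shows that every $\tau_y/p^2$ is a unit. The last assertion follows from \eqref{eq:flux}, since $\theta\neq0$.
\end{proof}

\subsection{The main theorem}
Let $\bar\varphi\colon\bar C\to\bar X$ be the geometric generic fiber of $\varphi$. By \eqref{eq:star} and Lemma \ref{lem:links}, all nodes are smoothed. So $\bar C$ is smooth and connected.

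\begin{prop}\label{prop:generic}
The map $\bar\varphi$ is a semiregular immersion, birational onto its image, with $h^0(N_{\bar\varphi})=0$ and $h^1(N_{\bar\varphi})=p_g$.
\end{prop}
\begin{proof}
Consider the ideal generated by the components of $d\varphi$, regarded as sections of $\omega_{\cC/W}$. On $\Gamma_F\setminus Z$ it is $(p)$, because $\psi$ has no zeros. At smooth points of $\Gamma$ on $\Gamma_D$ it is the unit ideal. At a node,
\[
d\varphi=\big(z\alpha'(z)-w\beta'(w)\big)\,dz/z .
\]
At a point of $Z$, the series $\alpha'$ is divisible by $p$, hence by $zw$, and the ideal is $(w)$. At a link it is $(z,w)$. All these ideals become trivial when $p$ is inverted. So $\bar\varphi$ is an immersion.

By \eqref{eq:star}, $\Gamma_F$ is a Cartier divisor on $\cC$. The line bundle
\[
\mathcal N=\omega_{\cC/W}(-\Gamma_F)\otimes\varphi^*K^{-1}
\]
has generic fiber $N_{\bar\varphi}$. It restricts to $N_u$ on each block and to $\nu$ on $\Gamma_D$. We get an exact sequence
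\[
0\to\nu(-Z)\to\mathcal N|_\Gamma\to\bigoplus N_u\to0 .
\]
By Definition \ref{def:block}(3) and Lemma \ref{lem:network}, $\mathcal N|_\Gamma$ has $h^0=0$ and $h^1=p_g$. The same holds for $N_{\bar\varphi}$ by semicontinuity. Hence $h^0(\bar\varphi^*K)=p_g$. Pull back of canonical sections is injective on the special fiber by \eqref{eq:D}, and so also on the generic fiber. Therefore $\bar\varphi$ is semiregular.

Let $d$ be the degree of $\bar\varphi$ onto its image. Then $\bar\varphi$ is an \'etale cover of degree $d$ followed by an immersion $\iota$. We have $h^0(N_\iota)=0$ and $h^1(N_\iota)\ge p_g$. Thus $-p_g=d\chi(N_\iota)\le-dp_g$, which gives $d=1$ if $p_g>0$.

If $p_g=0$, let $P_i\subset\Sigma_\ell$ be a piece which occurs only once. In the completed local ring of $\cX$ at the generic point of $D_\ell$, the divisor $\Div\varphi$ is a sum of regular branches, one for each $D_j$ mapping to $D_\ell$. There are no links. So by Lemma \ref{lem:links}, the branch of $D_j$ determines $P_j$ as the set of points where it fails to extend modulo $p^3$. Hence the branch of $D_i$ has multiplicity one. Since $\Div\varphi$ is $d$ times the image of $\varphi$, again $d=1$.
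\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
Let $n=mn_1$. Each map in Proposition \ref{prop:admissible} gives a rigid regular curve on $\bar X$. Its class is numerically $nL$, since this holds on the special fiber. Its genus is $nK.L+1-p_g$, since $\chi(N_{\bar\varphi})=-p_g$.

The map $\varphi$ is finite, so it is the stable model of $\bar\varphi$. By uniqueness of stable reduction, nonisomorphic admissible maps give different curves.

Rigid maps are isolated points of the space of stable maps. They are therefore defined over the algebraic closure of the finitely generated field used in Section \ref{sec:model}. Embedding this closure in $\mathbb C$, we obtain at least $c_1(m-1)!$ such curves on $X$. For a suitable $c>0$, this exceeds $n^{cn}$ when $m$ is large. Take for $n_0$ a large multiple of $n_1$.
\end{proof}

\section{Deformation to curves of higher genus}
It remains to raise the genus one step at a time. At a node this is the usual smoothing. Since two branches of our curves may be tangent, we give the argument in general. We work over $\mathbb C$.

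\begin{lem}\label{lem:raise}
Let $E\subset X$ be a singular regular curve of geometric genus $g$ with $E.L>K.L$. Then $E$ deforms to a regular curve of geometric genus $g+1$.
\end{lem}
\begin{proof}
No curve of this degree lies in a canonical divisor. So for the maps below, semiregularity means that the pull back of $K$ has exactly $p_g$ sections. Let $\varphi\colon C\to X$ be the normalization of $E$, and put $h=h^0(N_\varphi)$.

Choose two branches through a singular point, with order of contact $\mu$. Glue them to obtain an immersion $\varphi'\colon C'\to X$, where $C'$ has the single singularity $y^2=x^{2\mu}$. Since $H^0(\varphi'^*K)\subset H^0(\varphi^*K)$, the map $\varphi'$ is semiregular. By \cite[Theorem 1]{N}, its deformation space $S$ is smooth, of dimension $h+\mu$.

By Weierstrass preparation, the deformed curves have local equations $y^2=f_s(x)$, with $f_s$ monic of degree $2\mu$. Let $S'$ be the germ of the space of triples $(s,f',f'')$ with $f_s=f'^2f''$, where $f'$ and $f''$ are monic of degrees $\mu-1$ and $2$. It is finite over $S$, and
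\[
\dim S'\ge(h+\mu)+(\mu+1)-2\mu=h+1 .
\]
Over $S'$, replace the local curve by $y_1^2=f''(x)$, with $y=f'y_1$. This gives a flat family of curves $C_s$ with maps $\varphi_s$ to $X$, birational onto their images. Its central curve $C_0$ is $C$ with two points glued to a node.

Where $f''$ is a square, the normalization is a deformation of $\varphi$. This locus therefore has dimension at most $h$. So at a general point $s$ of a component of $S'$, the curve $C_s$ is smooth of genus $g+1$.

Put $M_s=\omega_{C_s}\otimes\varphi_s^*K^{-1}$. By semicontinuity $h^0(\varphi_s^*K)=p_g$, and hence $h^0(M_s)=h+1$, throughout the family. The sections of $M_0$ vanishing at the node form $H^0(N_\varphi)$, which has dimension $h$. Thus some section is nonzero at the node, and it extends to the family. So $M_s$ has no base points near the node.

For general $s$, let $R$ be the ramification divisor of $\varphi_s$. It is supported near the node. By the lemma of Arbarello and Cornalba \cite{AC}, the tangent space at a general point of a reduced family of pairwise distinct birational maps injects into the sections of the normal sheaf modulo torsion. Here this gives $h+1\le h^0(M_s(-R))$. So $R$ lies in the base locus of $M_s$, and $R=0$. Hence $\varphi_s$ is a semiregular immersion.
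\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
The lower bound is necessary by \eqref{eq:bound}, and the upper bound holds for every integral curve. Take $n_0$ as in Theorem \ref{thm:2}, with $n_0L^2>K.L$. That theorem gives the lowest genus, and repeated use of Lemma \ref{lem:raise} gives all the others.
\end{proof}

\begin{rem}
The proofs apply to any polarized surface $(X,L)$ such that every nonzero torsion free quotient of $\Omega_X^1$ has positive $L$-degree.
\end{rem}

\begin{thebibliography}{SWZ}
\bibitem[AC]{AC} E. Arbarello and M. Cornalba, \emph{Su una congettura di Petri}, Comment. Math. Helv. 56 (1981).
\bibitem[B]{B} S. Bloch, \emph{Semi-regularity and de Rham cohomology}, Invent. Math. 17 (1972).
\bibitem[Bo]{Bo} F. Bogomolov, \emph{Holomorphic tensors and vector bundles on projective varieties}, Math. USSR Izv. 13 (1979).
\bibitem[BHT]{BHT} F. Bogomolov, B. Hassett and Y. Tschinkel, \emph{Constructing rational curves on K3 surfaces}, Duke Math. J. 157 (2011).
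\bibitem[Ca]{Ca} J. W. S. Cassels, \emph{An embedding theorem for fields}, Bull. Austral. Math. Soc. 14 (1976).
\bibitem[C]{C} X. Chen, \emph{Rational curves on K3 surfaces}, J. Algebraic Geom. 8 (1999).
\bibitem[CGL]{CGL} X. Chen, F. Gounelas and C. Liedtke, \emph{Curves on K3 surfaces}, Duke Math. J. 171 (2022).
\bibitem[CC]{CC} L. Chiantini and C. Ciliberto, \emph{On the Severi varieties of surfaces in $\mathbb P^3$}, J. Algebraic Geom. 8 (1999).
\bibitem[CS]{CS} L. Chiantini and E. Sernesi, \emph{Nodal curves on surfaces of general type}, Math. Ann. 307 (1997).
\bibitem[CF]{CF} C. Ciliberto and F. Flamini, \emph{On the branch curve of a general projection of a surface to a plane}, Trans. Amer. Math. Soc. 363 (2011).
\bibitem[DS]{DS} T. Dedieu and E. Sernesi, \emph{Equigeneric and equisingular families of curves on surfaces}, Publ. Mat. 61 (2017).
\bibitem[DI]{DI} P. Deligne and L. Illusie, \emph{Rel\`evements modulo $p^2$ et d\'ecomposition du complexe de de Rham}, Invent. Math. 89 (1987).
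\bibitem[E]{E} J. Edmonds, \emph{Minimum partition of a matroid into independent subsets}, J. Res. Nat. Bur. Standards 69B (1965).
\bibitem[KM]{KM} J. Kahn and V. Markovic, \emph{Counting essential surfaces in a closed hyperbolic three-manifold}, Geom. Topol. 16 (2012).
\bibitem[KnM]{KnM} F. Knudsen and D. Mumford, \emph{The projectivity of the moduli space of stable curves I}, Math. Scand. 39 (1976).
\bibitem[KS]{KS} K. Kodaira and D. C. Spencer, \emph{A theorem of completeness of characteristic systems of complete continuous systems}, Amer. J. Math. 81 (1959).
\bibitem[LL]{LL} J. Li and C. Liedtke, \emph{Rational curves on K3 surfaces}, Invent. Math. 188 (2012).
\bibitem[Ma]{Ma} S. Maugeais, \emph{Aller-retour vers l'ins\'eparable}, arXiv:0909.2532.
\bibitem[MR]{MR} V. B. Mehta and A. Ramanathan, \emph{Semistable sheaves on projective varieties and their restriction to curves}, Math. Ann. 258 (1982).
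\bibitem[Mi]{Mi} Y. Miyaoka, \emph{Deformations of a morphism along a foliation and applications}, Proc. Sympos. Pure Math. 46, Part 1 (1987).
\bibitem[Mo]{Mo} S. Mori, \emph{Projective manifolds with ample tangent bundles}, Ann. of Math. 110 (1979).
\bibitem[Mu]{Mu} D. Mumford, \emph{Lectures on curves on an algebraic surface}, Ann. of Math. Studies 59, 1966.
\bibitem[N]{N} T. Nishinou, \emph{Obstructions to deforming maps from curves to surfaces}, arXiv:1901.11239.
\bibitem[OV]{OV} A. Ogus and V. Vologodsky, \emph{Nonabelian Hodge theory in characteristic $p$}, Publ. Math. IH\'ES 106 (2007).
\bibitem[SB]{SB} N. I. Shepherd-Barron, \emph{Semi-stability and reduction mod $p$}, Topology 37 (1998).
\bibitem[SWZ]{SWZ} J. Song, H. Wen and Z. Zhang, \emph{The Hurwitz existence problem in prime degree}, arXiv:2609.20572.
\end{thebibliography}
\end{document}
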